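# Free quotients of fibre groups and the monodromy of fibered Kähler groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a projective group be an extension of a cocompact Fuchsian group by a finitely generated group $K$. Arapura proved that the connected algebraic monodromy group on the abelianization of any finite index subgroup $H\subset K$ is semisimple of symplectic Hermitian type. We pass from the abelianization of $H$ to its largest residually free quotient. We show that this quotient, with its monodromy, is built from a family of tori and finitely many everywhere smooth families of curves over a compact base. We also determine exactly which groups and representations occur in Arapura's theorem. As a consequence, every Kähler surface-by-surface group with infinite monodromy is the fundamental group of a Kodaira fibration. This solves a problem of Hughes, Llosa Isenrich, Py, Stover and Vidussi.

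## 1. Introduction

Manifolds are connected. A *fibration* is a surjective holomorphic map with connected fibres. A *surface group* is the fundamental group $S_h$ of a closed orientable surface of genus $h\ge2$. A *Kodaira fibration* is a non-isotrivial smooth family of compact curves over a compact curve. The unit disc is $\mathbb D$.

Consider an extension

$$1\to K\to\Gamma\to Q\to1 \tag{1}$$

with $K$ finitely generated and $Q$ a cocompact Fuchsian group. These $Q$ are the hyperbolic orbifold groups $\Gamma_{g;\vec m}$ of [A]. The other orbifold groups are virtually abelian, and we do not consider them. Arapura asks which extensions (1) are *projective*, that is, fundamental groups of smooth complex projective varieties.

Let $H\subset K$ have finite index. Its normalizer has finite index in $\Gamma$ and acts on $V_H=H_1(H,\mathbb Q)$. Let $G_H\subset GL(V_H)$ be the identity component of the Zariski closure of this action.

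### Previous results

* Arapura's main theorem [A, Theorem 3.6] says that if $\Gamma$ is projective, then $G_H$ is semisimple of symplectic Hermitian type. He realizes many such groups [A, Proposition 5.1], but his necessary and sufficient conditions do not match.
* Jiang and Li [JL] recently proved that every Kähler group is projective. They also show, for Kähler fibrations over projective bases of any dimension, that the first cohomology of the image of the fibre group is a variation of Hodge structure that extends over the singular fibres [JL, §§3–5].
* Suppose $K$ and $Q$ are surface groups. An aspherical Kähler *surface* with fundamental group $\Gamma$ is a smooth family of curves [Hi, Ka, Ko]. For general Kähler groups with a normal surface subgroup, Bregman–Zhang [BZ] and Nicolás [N] give conditions that force a virtual product. Whether a Kähler surface-by-surface group is a Kodaira fibration group is posed as a problem in [HLPSV, §8].

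### Results

Let $\mathcal N(H)$ be the set of minimal elements among the normal subgroups $N\subset H$ for which $H/N$ is a surface group.

**Theorem A.** *In (1), let $\Gamma=\pi_1(X)$ with $X$ compact Kähler, and let $H\subset K$ have finite index.*

*(a) The set $\mathcal N(H)$ is finite. Every surjection from $H$ onto a nonabelian free group factors through $H/N$ for some $N\in\mathcal N(H)$.*

*Moreover, there are a finite étale cover $X'\to X$ and a fibration $X'\to B$ onto a compact curve, with $\ker(\pi_1X'\to\pi_1B)=H$, such that the following hold.*

*(b) Each $N\in\mathcal N(H)$ is normal in $\pi_1X'$. There are a smooth proper family of curves $\mathcal C_N\to B$ and a surjective holomorphic $B$-map $X'\to\mathcal C_N$ that induces an isomorphism $\pi_1(X')/N\cong\pi_1(\mathcal C_N)$.*

*(c) The local system $H_1(H,\mathbb Z)/\mathrm{torsion}$ underlies a real-polarized variation of Hodge structure of type $\{(-1,0),(0,-1)\}$ on all of $B$. If $X$ is projective, it comes from an abelian scheme over $B$.*

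Part (c) implies Arapura's theorem. It is essentially contained in [JL], and we include a short proof. **Parts (a) and (b) are new.** Their analogues hold for fibrations over bases of any dimension (Corollary 5.2 and Theorem 6.1).

By (a), the largest residually free quotient of $H$ is the image of

$$H\longrightarrow H_1(H,\mathbb Z)/\mathrm{torsion}\ \times\prod_{N\in\mathcal N(H)}H/N .$$

By (b) and (c), the monodromy on every factor is that of a smooth proper holomorphic family over $B$. The map $X'\to B$ may have singular fibres, and $H$ is not assumed to be Kähler or even finitely presented.

The next theorem is the optimal form of Arapura's conclusion.

**Theorem B.** *Let $V$ be a finite-dimensional rational vector space and $G\subset GL(V)$ a connected $\mathbb Q$-group. The following are equivalent.*

1. *$(G,V)\cong(G_H,V_H)$ for some projective extension (1) and some $H$.*
2. *The same holds with $H=K$ free abelian and $\Gamma=K\rtimes S_g$.*
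3. *$G$ is normal in the derived Mumford–Tate group of some polarizable Hodge structure of type $\{(-1,0),(0,-1)\}$ on $V$, and no $\mathbb Q$-simple factor of $G^{\rm ad}$ is $PGL_{2,\mathbb Q}$.*

For example, $SL_{2,\mathbb Q}$ satisfies Arapura's necessary condition but occurs in no representation. On the other hand, $\mathrm{Res}_{E/\mathbb Q}SL_2$ occurs for every totally real field $E\ne\mathbb Q$, a case not covered by [A, Proposition 5.1]. The proof of Theorem B refines the arguments of [A]. The new method of this paper is in the proof of Theorem A.

Theorem A answers Arapura's question completely for a class of nonabelian kernels. A *limit group* is a finitely generated group in which every finite subset is mapped injectively by some homomorphism to a free group. Free groups and surface groups are limit groups [Ba].

**Corollary C.** *In (1), let $K$ be a nonabelian limit group. The following are equivalent.*

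1. *$\Gamma$ is Kähler.*
2. *$\Gamma$ is projective.*
3. *$K$ is a surface group, the outer action of $Q$ preserves orientation, and for some cocompact Fuchsian realization of $Q$ there is a $Q$-equivariant holomorphic map from $\mathbb D$ to the Teichmüller space of $K$, suitably oriented.*

*In particular, a Kähler surface-by-surface group is the fundamental group of a smooth family of curves over a compact curve. The family is a Kodaira fibration if the outer action has infinite image, and is isotrivial otherwise.*

No condition on the pairs $(G_H,V_H)$ alone can give this criterion. To see this, precompose the monodromy of a Kodaira fibration with a surjection of surface groups that factors through a free group. All the pairs $(G_H,V_H)$ are unchanged. The new surface bundle has infinite monodromy and signature zero, whereas Kodaira fibrations have positive signature. By Corollary C its group is not Kähler.

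The profinite recognition of Kodaira fibration groups is related in [HLPSV, §8] to an open question on normal subgroups. Our method gives an unconditional statement.

**Corollary D.** *A residually finite Kähler group with the same profinite completion as a Kodaira fibration group is itself a Kodaira fibration group, with the same base and fibre genera.*

### Method

Let $F$ be a smooth fibre. A free quotient of $K$ gives holomorphic $1$-forms on $F$. In §3 we use Simpson's $\mathbb C^*$-action to show that all their iterated integrals factor through $K$. In §4 we show that these integrals detect the entire fundamental group of the curve from which the forms come. This produces surface quotients of $K$ (§5), which we then put in families (§6).

Using Hodge theory on completions of $\pi_1$ to control subvarieties is an idea from work on the Shafarevich conjecture [EKPR]. Section 4 adapts Wermer's Cauchy transform method [W], and is related to Brudnyi's work on vanishing iterated integrals [Br].

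## 2. Standard results

**(F1) Fibrations** ([C, Theorem 5.14], [P, Theorem 2.23]). If $\Gamma=\pi_1(X)$ in (1) with $X$ compact Kähler, then $Q$ has a cocompact Fuchsian realization and there is an equivariant holomorphic map $\tilde f:\tilde X\to\mathbb D$ that descends to a fibration $X\to\mathbb D/Q$. The group $K$ is the image of the fundamental group of a smooth fibre.

**(F2) Maps to curves** (see [P]). Let $F$ be compact Kähler. By the Castelnuovo–de Franchis theorem, a space of holomorphic $1$-forms on $F$ of dimension at least $2$, with all wedge products zero, is pulled back by a holomorphic surjection onto a curve.

Up to isomorphism of the target, $F$ has only finitely many holomorphic surjections onto curves of genus at least $2$. This follows from the finiteness of fibrations onto such curves and the de Franchis–Severi theorem. Each such surjection has finite index image on fundamental groups.

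**(F3) Simpson's action** ([Si, §§3 and 6]). For a pointed compact Kähler manifold $M$, let $\mathcal R(M)$ be the Hopf algebra of functions on $\pi_1M$ spanned by the matrix coefficients of finite-dimensional complex representations.

Simpson's correspondence is an equivalence between all flat bundles and the iterated extensions of stable Higgs bundles with vanishing rational Chern classes. Concretely, a flat bundle can be written as $(E,D+\eta)$, where $(E,D=D'+D'')$ is a direct sum of harmonic bundles, $\eta$ is strictly block upper triangular, and $D'\eta=0$. The corresponding Higgs bundle has operator $D''+\eta$. The equivalence respects tensor products, pullbacks and the fibre at the base point.

Doubling the Higgs field therefore defines a Hopf algebra automorphism $T$ of $\mathcal R(M)$ with the following properties.

* **(T1)** $T$ commutes with pullback by pointed holomorphic maps.
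* **(T2)** Let $\eta$ be a strictly upper triangular matrix of $1$-forms with $\eta\wedge\eta=0$. If $\eta$ is holomorphic, $T$ takes the entries of the monodromy matrix of $d+\eta$ to those of $d+2\eta$. If $\eta$ is antiholomorphic, $T$ fixes them.

Property (T2) is the case of the trivial harmonic bundle, for which $D'=\partial$ and $D''=\bar\partial$.

**(F4) Teichmüller spaces.** For an oriented surface group $S$, let $\mathcal T(S)$ be the space of conjugacy classes of discrete faithful representations $j:S\to\operatorname{Aut}\mathbb D$ compatible with the orientation. Put

$$\mathcal V(S)=\{(j,w):w\in\mathbb D\}/\operatorname{Aut}\mathbb D .$$

This is the Bers fibre space, and $\mathcal V(S)/S\to\mathcal T(S)$ is the universal marked curve. The group $\operatorname{Aut}^+(S)$ acts holomorphically by $\alpha(j,w)=(j\alpha^{-1},w)$.

The space $\mathcal V(S)$ is biholomorphic to the Teichmüller space of the once-punctured surface [Be]. It is therefore a bounded domain that is complete for the Carathéodory distance [E]. Siegel space is also such a domain.

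**Lemma 2.1.** *Let $D$ be a Carathéodory-complete bounded domain, and $Z$ a proper closed analytic subset of a complex manifold $M$. Every holomorphic map $M\setminus Z\to D$ extends to a holomorphic map $M\to D$.*

*Proof.* By Riemann's theorem the map extends with values in $\overline D$. By the same theorem, the Carathéodory pseudodistance of $M\setminus Z$ is the restriction of that of $M$. So a sequence in $M\setminus Z$ converging in $M$ has Cauchy image in $D$, and the limit lies in $D$. ∎

**Lemma 2.2.** *Given (1) and a finite index subgroup $H\subset K$, there is a finite index subgroup $\Gamma'\subset\Gamma$ such that $\Gamma'\cap K=H$ and $\Gamma'/H$ is a surface group.*

*Proof.* The group $N_\Gamma(H)/H$ maps to $Q$ with finite kernel and finite index image. Pass to the centralizer of this kernel, and to the preimage of a torsion-free finite index subgroup of $Q$. We obtain a central extension of a surface group by a finite abelian group $Z$. Its class in $H^2\cong Z$ vanishes on a subgroup of index $|Z|$. Take $\Gamma'/H$ to be the image of a splitting over that subgroup. ∎

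## 3. Iterated integrals and normal images

In §§3–5 we use the following hypothesis.

> **(∗)** The map $i:F\to X$ is a pointed holomorphic map of compact Kähler manifolds, and $H=i_*\pi_1F$ has a normalizer of finite index in $\pi_1X$.

A finitely generated group has finitely many subgroups of each index. Hence (∗) is inherited by the cover of $F$ associated with any finite index subgroup of $H$.

Call linearly independent classes $u_1,\dots,u_r\in\operatorname{Hom}(H,\mathbb C)$, with $r\ge2$, a *free family* if there is a homomorphism

$$\mu:H\to\mathbb C\langle\!\langle t_1,\dots,t_r\rangle\!\rangle^\times,\qquad \mu(g)=1+\sum_j u_j(g)t_j+\cdots,$$

into noncommutative power series. A surjection onto a free group with basis $x_1,\dots,x_r$ gives a free family through the Magnus map $x_j\mapsto1+t_j$.

**Proposition 3.1.** *Assume (∗). Let $u_1,\dots,u_r$ be a free family, and let $\omega_j$ be the holomorphic form representing the $(1,0)$-part of $u_j\in H^1(F,\mathbb C)$. Then $\omega_j\wedge\omega_k=0$ for all $j,k$. For every word $w=j_1\cdots j_n$, the iterated integral*

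$$J_w(g)=\int_g\omega_{j_1}\cdots\omega_{j_n}\qquad(g\in\pi_1F)$$

*depends only on $i_*g$.*

*Proof.* Replacing $X$ by a finite cover, we may assume that $H$ is normal. Write $\mu=\sum_w\mu_wt_w$, and regard each $\mu_w$ as a function on $\pi_1F$.

The cocycle $u_j\cup u_k$ is, up to sign, the coboundary of $\mu_{jk}$. So its $(2,0)$-part $\omega_j\wedge\omega_k$ is an exact holomorphic form, and hence is zero. In particular, $J_w$ is homotopy invariant.

Let $\mathcal B=i^*\mathcal R(X)\subset\mathcal R(F)$. This subalgebra consists of functions that factor through $H$, and it is $T$-stable by (T1). We show that $J_w\in\mathcal B$.

*Step 1: every $\mu_w$ lies in $\mathcal B$.* We use induction on the length $n\ge1$ of $w$. Let $\mathfrak a\subset\mathbb CH$ be the augmentation ideal. The group $\pi_1X$ acts by conjugation on the finite-dimensional algebra $\mathbb CH/\mathfrak a^{n+2}$. Since the $u_j$ are independent, $\mu$ maps this algebra onto the free algebra truncated above degree $n+1$. Thus the coefficients in degree $n+1$ of

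$$g\longmapsto\mu(g)\,t_j\,\mu(g)^{-1}$$

are restrictions of matrix coefficients of $\pi_1X$, and lie in $\mathcal B$.

Let $\mu_{(n)}$ be the part of $\mu$ of degree $n$. The part of $\mu t_j\mu^{-1}$ of degree $n+1$ equals $[\mu_{(n)},t_j]$ plus terms whose coefficients are polynomials in the $\mu_v$ with $|v|<n$. By induction, the coefficients of $[\mu_{(n)},t_j]$ lie in $\mathcal B$.

The linear map $p\mapsto([p,t_1],[p,t_2])$ is injective on homogeneous polynomials of positive degree, because the centralizer of $t_j$ is $\mathbb C[t_j]$. Hence the coefficients of $\mu_{(n)}$ lie in $\mathcal B$.

*Step 2: $J_w$ is a spectral projection of $\mu_w$.* For $\varphi\in\mathcal R(F)$, extended linearly to the group ring, put

$$\sigma_n(\varphi)(g_1,\dots,g_n)=\varphi\big((g_1-1)\cdots(g_n-1)\big).$$

The space $\mathcal R_n=\ker\sigma_{n+1}$ is finite-dimensional, and there is an exact sequence

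$$0\to\mathcal R_{n-1}\to\mathcal R_n\xrightarrow{\ \sigma_n\ }H^1(F,\mathbb C)^{\otimes n}.$$

Since $\sigma_n$ is an iterated reduced coproduct, this sequence is $T$-equivariant.

By (T2) for $2\times2$ matrices, $T$ acts by $2$ on $H^{1,0}$ and by $1$ on $H^{0,1}$. Its eigenvalues on $\mathcal R_{n-1}$ are therefore among $1,2,\dots,2^{n-1}$. It follows that $\sigma_n$ is injective on the generalized $2^n$-eigenspace of $\mathcal R_n$. Let $P$ be the spectral projection of $\mathcal R_n$ onto this space. It is a polynomial in $T$.

Both $\mu_w$ and $J_w$ lie in $\mathcal R_n$, and

$$\sigma_n(\mu_w)=u_{j_1}\otimes\cdots\otimes u_{j_n},\qquad \sigma_n(J_w)=\omega_{j_1}\otimes\cdots\otimes\omega_{j_n}.$$

The second tensor is the $2^n$-eigencomponent of the first. So $\sigma_n(P\mu_w)=\sigma_n(J_w)$.

Up to sign, $J_w$ is the corner entry of the monodromy of a connection $d+\eta$, where $\eta$ has the forms $\omega_{j_k}$ on its superdiagonal and zeros elsewhere. Thus $TJ_w=2^nJ_w$ by (T2). We conclude that $J_w=P\mu_w\in\mathcal B$. ∎

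## 4. Holomorphic iterated integrals detect loops

Let $\Omega$ be a space of holomorphic $1$-forms on $F$ with $\Omega\wedge\Omega=0$ and basis $\omega_1,\dots,\omega_r$, where $r\ge2$. By (F2) these forms come from a curve. Put $\delta=d/\omega_1$. The functions

$$\delta^k(\omega_j/\omega_1),\qquad k\ge0,\quad 1\le j\le r, \tag{2}$$

generate over $\mathbb C$ a subfield of the function field of that curve. This subfield defines a compact curve $C(\Omega)$ and a holomorphic surjection $q:F\to C(\Omega)$.

The subfield is the smallest one that contains all ratios of forms in $\Omega$ and is stable under $d/\omega$ for every nonzero $\omega\in\Omega$. So the construction is independent of the basis. It is also natural: a finite covering $p:F'\to F$ with $p^*\Omega\subset\Omega'$ induces a map $C(\Omega')\to C(\Omega)$.

Writing $\omega=d\varphi/(d\varphi/\omega)$, with $\varphi$ a nonconstant function on $C(\Omega)$, shows that each $\omega\in\Omega$ descends to $C(\Omega)$. The descended form is holomorphic because its pullback is. Thus $C(\Omega)$ has genus at least $r$.

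**Proposition 4.1.** *A loop in $C=C(\Omega)$ on which all iterated integrals of $\omega_1,\dots,\omega_r$ of positive length vanish is null-homotopic.*

*Proof.* Integrating from a base point $c$ of the universal cover $\tilde C$ gives holomorphic functions $J_w$ on $\tilde C$, with $J_\emptyset=1$. The series $J=\sum J_wt_w$ satisfies $J(gp)=J(gc)J(p)$ for $g\in\pi_1C$. Let $\Lambda$ be the kernel of the homomorphism $g\mapsto J(gc)$, and put $\Sigma=\tilde C/\Lambda$. We must show that $\Lambda=1$.

The $J_w$ descend to $\Sigma$. By the shuffle formula their linear span $\mathcal A$ is an algebra. Put $z=J_1$, so that $dz=\omega_1$. Since $J_w\,dz=dJ_{w1}$,

$$a\,dz\ \text{ is exact on $\Sigma$ for every }a\in\mathcal A. \tag{3}$$

*Step 1: separation.* Let $p,p'\in\Sigma$ be noncritical points of $z$ with $z(p)=z(p')$, and let $s,s'$ be the corresponding local inverses of $z$. We claim that if $a\circ s=a\circ s'$ as germs for all $a\in\mathcal A$, then $p=p'$.

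Differentiating $J_j\circ s=J_j\circ s'$ repeatedly shows that the functions (2) have the same pullback under $s$ and $s'$. They generate the function field of $C$, so $p$ and $p'$ have the same image in $C$. Hence $p'=gp$ for some $g\in\pi_1C$. Now $J(p')=J(p)$ gives $g\in\Lambda$, which proves the claim.

*Step 2: choice of a curve.* The singular flat metric $|dz|$ on $\Sigma$ is lifted from the compact curve $C$, so its closed balls are compact. Let $Z$ be the discrete set of zeros of $dz$. Since $z(Z)$ is countable, we may multiply $\omega_1$ by a constant so that no horizontal segment joins two points of $Z$.

Suppose that $\Lambda\ne1$. The surface $\Sigma$ is noncompact, since $z$ is nonconstant. So $\Lambda$ is free and $H_1(\Sigma,\mathbb Z)\ne0$. Choose a simple closed curve $\gamma\subset\Sigma$ that is not null-homologous. We may take it polygonal, disjoint from $Z$, and without horizontal edges.

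Call a horizontal line $\ell\subset\mathbb C$ *generic* if it avoids $z(Z)$ and the images of the vertices of $\gamma$. By completeness, $z$ maps each component $L$ of $z^{-1}(\ell)$ bijectively onto $\ell$. Let $s_L$ be the real analytic inverse. Orient all horizontal lines and rays from left to right.

*Step 3: the intersection number $\gamma\cdot L$ is zero for each such $L$.* For $a\in\mathcal A$ set

$$c_a(\zeta)=\frac1{2\pi i}\int_\gamma\frac{a\,dz}{z-\zeta},\qquad \zeta\notin z(\gamma).$$

By (3), $\int_\gamma az^k\,dz=0$ for all $k\ge0$. Thus $c_a$ vanishes near infinity.

The line $\ell$ meets $z(\gamma)$ in finitely many points. At such a point $\zeta_0$, split $\gamma$ into short segments through the points of $\gamma\cap z^{-1}(\zeta_0)$ and a remainder. The remainder contributes a function holomorphic near $\zeta_0$. By the residue theorem, the contributions of a segment on its two sides continue holomorphically across $\zeta_0$ and differ by $\pm a\circ s_L$. Here $L$ is the component that the segment crosses, and the sign is the local intersection number, up to one global convention.

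Move along $\ell$ from the far left to the far right and add these jumps. Since $c_a$ vanishes at both ends, the identity theorem gives

$$\sum_L(\gamma\cdot L)\;a\circ s_L=0\quad\text{on }\ell,\qquad\text{for all }a\in\mathcal A .$$

This is a finite sum. By Step 1, the maps $a\mapsto a\circ s_L$ are distinct ring homomorphisms from $\mathcal A$ to the field of meromorphic germs at a point of $\ell$. By linear independence of characters, every $\gamma\cdot L$ is zero.

*Step 4: $\gamma$ bounds.* Call $p\in\Sigma\setminus\gamma$ *generic* if it lies over a generic line. Such points are dense. Let $r_+(p)$ and $r_-(p)$ be the horizontal rays to the right and to the left of $p$. By Step 3 we can define

$$n(p)=\gamma\cdot r_+(p)=-\gamma\cdot r_-(p).$$

Now let $p$ be any point outside $\gamma\cup Z$. By the choice of direction, at least one of its two rays avoids $Z$. The rays on that side from nearby points stay parallel to it until their images have passed beyond the compact set $z(\gamma)$. So $n$ is constant on the generic points near $p$. Since $Z$ is discrete, $n$ extends to a locally constant function on $\Sigma\setminus\gamma$.

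This function changes by $\pm1$ across $\gamma$. Hence $\gamma$ separates $\Sigma$, and $n\ne0$ on one of the two components, say $U$. Both rays from a generic point of $U$ meet $\gamma$, so that point is within distance $\operatorname{diam}z(\gamma)$ of $\gamma$. Thus $\overline U$ is compact and $\gamma$ is null-homologous. This is a contradiction. ∎

Propositions 3.1 and 4.1 together give the following.

**Corollary 4.2.** *Assume (∗). Suppose that the $(1,0)$-parts of a free family span a space $\Omega$ of dimension at least $2$. Then $q_*:\pi_1F\to\pi_1C(\Omega)$ factors through $H$.*

## 5. A relative Siu–Beauville theorem

Assume (∗). Call a normal subgroup $N\subset H$ *holomorphic* if $i_*^{-1}(N)=\ker q_*$ for some holomorphic map $q:F\to C$ to a compact curve of genus at least $2$ with $q_*$ surjective. Then $H/N\cong\pi_1C$. By (F2), there are finitely many holomorphic subgroups.

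**Theorem 5.1.** *Assume (∗). The kernel of every surjection $\psi:H\to\mathbb F$ onto a nonabelian free group contains a holomorphic subgroup.*

For $F=X$ this is the classical theorem of Siu and Beauville.

*Proof.* Choose finite index normal subgroups $\mathbb F=\mathbb F^{(0)}\supset\mathbb F^{(1)}\supset\cdots$ with trivial intersection. Let $F_k\to F$ be the corresponding covers, with deck groups $D_k=\mathbb F/\mathbb F^{(k)}$. Let $U_k\subset H^1(F_k,\mathbb C)$ be the pullback of $H^1(\mathbb F^{(k)},\mathbb C)$, and let $\Omega_k$ be its projection to $H^{1,0}(F_k)$.

This projection is injective on $U_k$. Indeed, $u\cup\bar u=0$ for all $u\in U_k$, and for $u$ of type $(0,1)$ this forces $u=0$ by the Hodge–Riemann relations. So $\dim\Omega_k\ge2$, and we obtain maps $q_k:F_k\to C_k=C(\Omega_k)$. Corollary 4.2 gives

$$\ker i_*\subset\ker q_{k*}. \tag{4}$$

By naturality, $D_k$ acts on $C_k$, the map $q_k$ is equivariant, and there are compatible maps $C_l\to C_k$ for $l\ge k$.

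*The action of $D_k$ on $C_k$ is faithful.* The group $D_k$ acts freely on a finite graph with fundamental group $\mathbb F^{(k)}$. By the Lefschetz formula, each nonidentity element has trace $1$ on $U_k$, and so acts nontrivially there. Moreover $U_k\subset\Omega_k+\overline{\Omega_k}\subset q_k^*H^1(C_k,\mathbb C)$.

*The tower $(C_k)$ is eventually unramified.* The divisorial part of the zero scheme of $dq_k$ is $D_k$-invariant. It is therefore the pullback of an effective divisor $R_k$ on $F$. By the chain rule, for $l\ge k$ the pullback of $R_k-R_l$ to $F_l$ is $q_l^*\operatorname{Ram}(C_l/C_k)$. So the effective divisors $R_k$ decrease, and hence stabilize. Fix $k$ such that $C_l\to C_k$ is unramified for all $l\ge k$.

Lift $q_k$ to a map $\tilde q:\tilde F\to\mathbb D$ of universal covers. It is equivariant for a homomorphism $\theta$ from $\pi_1F$ to the cocompact Fuchsian group of all lifts of elements of $D_k$. The image $\Delta$ of $\theta$ contains $q_{k*}\pi_1F_k$, so it is cocompact. By (4), $\ker i_*\subset\ker\theta$.

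For $l\ge k$, the map $\tilde q$ is also a lift of $q_l$. Hence an element of $\ker\theta$ acts trivially on $C_l$, and by faithfulness it is trivial in $D_l$. This holds for all $l\ge k$, so $\ker\theta\subset\ker(\psi i_*)$.

Thus $\psi$ factors through surjections $H\to\Delta\to\mathbb F$. The second kills torsion, so it factors through $\pi_1C$, where $C$ is the compact curve $\mathbb D/\Delta$. In particular $C$ has genus at least $2$. The map $\tilde q$ descends to the required map $q:F\to C$. ∎

**Corollary 5.2.** *Assume (∗). The set $\mathcal N(H)$ is finite and consists of holomorphic subgroups. If $H/N'$ is a nonabelian limit group, then $N'$ contains a member of $\mathcal N(H)$.*

*Proof.* Let $N_1,\dots,N_m$ be the holomorphic subgroups. Suppose that $N'$ contains none of them. Choose $g_j\in N_j\setminus N'$ and a commutator $g_0\notin N'$. Some homomorphism from $H/N'$ to a free group kills none of $g_0,\dots,g_m$. Its image is a nonabelian free group, which contradicts Theorem 5.1.

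So $N'$ contains some $N_j$. This applies in particular when $H/N'$ is a surface group. Hence $\mathcal N(H)$ is exactly the set of minimal members of $\{N_1,\dots,N_m\}$, and all the assertions follow. ∎

The set $\mathcal N(H)$ depends only on the abstract group $H$. Its members are therefore holomorphic for *every* map $F\to X$ with image group $H$. This lets us vary the fibre.

## 6. Families of curves and the proof of Theorem A

**Theorem 6.1.** *Let $f:X\to Y$ be a fibration from a compact Kähler manifold to a complex manifold of any dimension. Let $K\subset\Gamma=\pi_1X$ be the image of the fundamental group of a smooth fibre. Let $H\subset K$ have finite index, let $N\in\mathcal N(H)$, and put $S=H/N$.*

*The subgroup $\Gamma_N$ that normalizes both $H$ and $N$ has finite index in $\Gamma$. For a suitable orientation of $S$, it acts through $\operatorname{Aut}^+(S)$, and there is a $\Gamma_N$-equivariant holomorphic map*

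$$\Phi:\tilde X\to\mathcal V(S).$$

*Proof.* Let $Y^0$ be the set of regular values of $f$, and $\tilde X^0$ its preimage in $\tilde X$. The map $\pi_1(f^{-1}Y^0)\to\Gamma$ is surjective. The homotopy sequence then shows that $K$ is normal and that $\Gamma/K$ is a quotient of $\pi_1Y^0$. Let $\hat Y\to Y^0$ be the corresponding cover.

The map $\tilde X^0\to\hat Y$ has connected fibres $\tilde X_y$, and $\mathcal F=\tilde X^0/H\to\hat Y$ is a proper submersion. Each fibre $F_y=\tilde X_y/H$ satisfies (∗), with image group $H$. By Corollary 5.2, $\mathcal N(H)$ is finite, so $\Gamma_N$ has finite index. The same corollary gives holomorphic maps $q_y:F_y\to C_y$ that induce $H\to S$.

*Uniqueness.* The subgroup $U=H^1(S,\mathbb Z)\subset H^1(F_y,\mathbb Z)$ equals $q_y^*H^1(C_y,\mathbb Z)$, so it is a Hodge substructure. Integration from a base point gives a map

$$a_y:F_y\to A_y=(U_y^{1,0})^*/H_1(S,\mathbb Z).$$

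This is $q_y$ followed by an Abel–Jacobi embedding of $C_y$. Hence $q_y$ is unique up to isomorphism of $C_y$.

Lift $q_y$ to $\tilde q_y:\tilde X_y\to\mathbb D$. The lift is equivariant for a Fuchsian representation $j_y$ of $S$, and the pair $(j_y,\tilde q_y)$ is unique up to $\operatorname{Aut}\mathbb D$. Define

$$\Phi(x)=(j_y,\tilde q_y(x))\qquad(x\in\tilde X_y),$$

allowing either orientation for the moment.

Let $g\in\Gamma_N$ induce the automorphism $\alpha$ of $S$. The map $\tilde q_y\circ g^{-1}$ on $\tilde X_{gy}$ is equivariant for $j_y\alpha^{-1}$. By uniqueness, $\Phi(gx)=\alpha\Phi(x)$.

*Holomorphy.* Restrict $\mathcal F$ to a small one-dimensional disc $W\subset\hat Y$ over which it has a section. The spaces $U_y^{1,0}$ have constant dimension and form a holomorphic subbundle of the Hodge bundle. So the $A_y$ form a holomorphic family of tori $\mathcal J\to W$, and the $a_y$ form a proper holomorphic map $a:\mathcal F_W\to\mathcal J$.

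The reduced image $\mathcal C$ of $a$ is an irreducible surface, flat over $W$. Its fibre cycles are $m_y[C_y]$ for some positive integers $m_y$. The intersection form of $S$ gives a constant class in $H^2(A_y,\mathbb Z)$, whose degree on $C_y$ is $\pm h$, where $h$ is the genus of $S$. The degree on the fibre cycle is independent of $y$, and $m_y=1$ for general $y$. Hence $m_y=1$ for all $y$.

It follows that $\mathcal C\to W$ is smooth at the general point of each fibre. The fibres of the normalization $\mathcal C^\nu\to W$ are thus generically reduced. They are Cartier divisors on a normal surface, so they are reduced. Each maps finitely and birationally onto the smooth curve $C_y$, and hence isomorphically. Therefore $\mathcal C^\nu\to W$ is a smooth family of curves.

The map $a$ lifts to $\mathcal F_W\to\mathcal C^\nu$ and marks this family by $S$. By the universal property in (F4), the orientation is constant over $W$, and $\Phi$ is holomorphic over $W$. Since $\hat Y$ is connected, only one orientation occurs, and $\Gamma_N$ preserves it. By Hartogs' theorem on separate holomorphy, $\Phi$ is holomorphic on $\tilde X^0$.

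Finally, Lemma 2.1 extends $\Phi$ to $\tilde X$. The extension is equivariant by continuity. ∎

**Proof of Theorem A.** Take the fibration given by (F1). Part (a) is Corollary 5.2, applied to the cover of a smooth fibre associated with $H$.

Choose $\Gamma'$ as in Lemma 2.2 and intersect it with the finitely many groups $\Gamma_N$, each of which contains $H$. Put $X'=\tilde X/\Gamma'$ and $B=\mathbb D/(\Gamma'/H)$. The general fibre of $X'\to B$ is connected. So this map is a fibration, and its kernel on fundamental groups is $H$.

(b) The composite $\tilde X\to\mathcal V(S)\to\mathcal T(S)$ is $H$-invariant. The map $\tilde X/H\to\mathbb D$ is proper with connected fibres, and $\mathcal T(S)$ is a bounded domain. So the composite factors through a $\Gamma_N$-equivariant holomorphic map

$$\tau:\mathbb D\to\mathcal T(S). \tag{5}$$

The group $\Gamma'/N$ acts freely and properly on the contractible manifold $\mathbb D\times_{\mathcal T(S)}\mathcal V(S)$. The quotient $\mathcal C_N$ is a smooth proper family of curves over $B$, with fundamental group $\Gamma'/N$. The map $(\tilde f,\Phi)$ descends to $X'\to\mathcal C_N$. It is surjective on general fibres, and hence surjective.

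(c) Put $V=H_1(H,\mathbb R)$, and let $i:F\to X'$ be any smooth fibre. Over the set $B^0$ of regular values, $V^*$ is a local subsystem of the polarized real variation with fibre $H^1(F,\mathbb R)$. So $V$ is a semisimple $\pi_1B$-module [D2, §1].

The map $H^2(\pi_1B,V)\to H^2(\Gamma',V)$ is injective. Indeed, a nontrivial irreducible summand of $V$ has $H^2(\pi_1B,\cdot)=0$ by Poincaré duality. For a trivial summand we use the injectivity of $H^2(B,\mathbb R)\to H^2(X',\mathbb R)$, which holds because $X'$ is Kähler.

By the five-term exact sequence, the natural map $H\to V$ extends to a cocycle $\Gamma'\to V$. The associated affine representation shows that every homomorphism $H\to\mathbb C$ is the restriction of a matrix coefficient of $\Gamma'$. Thus

$$H^1(H,\mathbb C)=H^1(F,\mathbb C)\cap i^*\mathcal R(X').$$

This space is $T$-stable, so it is a Hodge substructure.

We obtain a polarized variation on $B^0$ whose local system extends to $B$. By Lemma 2.1 its period map extends too. If $X$ is projective, the polarization can be chosen rational, and the variation defines an abelian scheme. ∎

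## 7. Proof of Theorem B

We use the following facts [D1, §§1.1–1.2]. Let $M$ be the Mumford–Tate group of a polarizable Hodge structure $h$ of type $\{(-1,0),(0,-1)\}$. The $M(\mathbb R)^+$-conjugacy class $\mathcal D_M$ of $h$ is a Hermitian symmetric domain and carries a polarized variation of Hodge structure. It is a product with one factor for each $\mathbb Q$-simple factor of $M^{\rm ad}$. By the minimality of $M$, the homomorphism $h$ projects nontrivially to each of these factors. So each has noncompact real points.

The implication (2)⇒(1) is trivial.

**(1)⇒(3).** By Theorem A(c), $G$ is the connected monodromy group of an abelian scheme over a compact curve $B$. Let $M$ be the Mumford–Tate group of a very general fibre. By André's theorem [An, §5, Theorem 1], $G$ is normal in $M^{\rm der}$.

Suppose that $PGL_{2,\mathbb Q}$ is a factor of $G^{\rm ad}$, and hence of $M^{\rm ad}$. Projecting the period map $\mathbb D\to\mathcal D_M$ gives a holomorphic map $p$ from $\mathbb D$ to the upper half plane. The monodromy preserves a lattice. So, after replacing $B$ by a finite étale cover, $p$ is equivariant for a homomorphism $\pi_1B\to PSL_2(\mathbb Z)$ with Zariski dense image.

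The composite of $p$ with the modular $j$-function is then a holomorphic function on the compact curve $B$. Hence $p$ is constant. The image of $\pi_1B$ fixes a point of the half plane and is therefore finite. This contradicts Zariski density.

**(3)⇒(2).** We adapt [A, §5.1]. If $G=1$, take the product of a genus $2$ curve and an abelian variety with first homology $V$.

Otherwise, $G^{\rm ad}$ is a product of some of the factors of $M^{\rm ad}$. The orbit $\mathcal D=G(\mathbb R)^+h$ is the corresponding factor of $\mathcal D_M$, and it carries the restricted variation. Choose a lattice $L\subset V$ and a neat arithmetic subgroup $\Lambda\subset G(\mathbb Q)\cap G(\mathbb R)^+$ that preserves $L$. The variation descends to the smooth quasiprojective variety $\Lambda\backslash\mathcal D$. By the Borel density theorem, $\Lambda$ is Zariski dense in $G$.

The Baily–Borel boundary of $\Lambda\backslash\mathcal D$ has codimension at least $2$. For $\mathbb Q$-simple factors of dimension greater than $3$, this is [BB, Proposition 3.15]. A three-dimensional adjoint factor other than $PGL_{2,\mathbb Q}$ is anisotropic and contributes no boundary.

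A general one-dimensional linear section $B$ of the compactification is therefore a smooth compact curve inside $\Lambda\backslash\mathcal D$. The map $\pi_1B\to\Lambda$ is surjective by the quasiprojective Lefschetz theorem [GM, p. 153]. The genus of $B$ is at least $2$, since its universal cover maps nontrivially to a bounded domain.

The abelian scheme over $B$ defined by the variation has a smooth projective total space. Its fundamental group is $L\rtimes\pi_1B$, and its connected monodromy group is $G$. ∎

## 8. Proofs of the corollaries

**Proof of Corollary C.** Clearly (2) implies (1).

Assume (1). Apply (F1) and Corollary 5.2 with $H=K$ and $N'=\{1\}$. Then $\mathcal N(K)$ consists of the trivial subgroup, so $K$ is a surface group and $\Gamma_N=\Gamma$. Theorem 6.1 and the map (5) give (3).

Assume (3). The group $\Gamma$ acts on the contractible manifold $Z=\mathbb D\times_{\mathcal T(K)}\mathcal V(K)$, through $Q$ on the first factor and through $\operatorname{Aut}^+(K)$ on the second. Let $\Gamma'$ be the preimage of a torsion-free normal subgroup of finite index in $Q$. Then $Z/\Gamma'$ is a smooth family of curves of genus at least $2$ over a compact curve, so it is projective.

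By Serre's construction [Se], there is a simply connected projective manifold $P$ with a free action of $\Gamma/\Gamma'$. Then $(Z\times P)/\Gamma$ is a projective manifold with fundamental group $\Gamma$. This proves (2).

If $Q$ is a surface group, $Z/\Gamma$ is itself the required family. It is isotrivial exactly when the map $\mathbb D\to\mathcal T(K)$ is constant. A constant map forces finite monodromy, because point stabilizers in the mapping class group are finite. Conversely, if the monodromy is finite, the map descends to a compact curve and is constant. ∎

**Proof of Corollary D.** Let $\Gamma=\pi_1X$ be the given Kähler group, and let $\Pi$ be a Kodaira fibration group with $\hat\Gamma\cong\hat\Pi$. Write $1\to S_h\to\Pi\to S_g\to1$.

By [HLPSV, Theorem C], an isomorphism between profinite completions of Kähler groups matches their surjections with finitely generated kernel onto cocompact Fuchsian groups. So there is a surjection $\Gamma\to S_g$, with finitely generated kernel $K$, whose completion is identified with $\hat\Pi\to\hat S_g$. By Lemma 2.2, the kernels of the completed maps are $\hat K$ and $\hat S_h$. Hence $\hat K\cong\hat S_h$. By (F1), $K$ is the image of the fundamental group of a smooth fibre $F$.

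Fix a prime $p$ and a field embedding $\mathbb Q_p\subset\mathbb C$. Together with $\hat K\cong\hat S_h$, these identify $H^1(K,\mathbb C)$ with $H^1(S_h,\mathbb C)$.

Take a surjection $\psi$ from $S_h$ onto a free group of rank $h$. Its Magnus map extends continuously to $\hat S_h\to\mathbb Z_p\langle\!\langle t_1,\dots,t_h\rangle\!\rangle^\times$. Restricting to $K$ gives a free family for $K$, which spans a Lagrangian subspace of $H^1(S_h,\mathbb C)$.

The subspace $W=H^1(K,\mathbb C)\cap H^{0,1}(F)$ meets its conjugate in $H^1(K,\mathbb C)$ trivially, so $\dim W\le h$. The Lagrangians that meet $W$ trivially thus form a nonempty Zariski open set. Since $Sp_{2h}(\mathbb Z)$ is Zariski dense in $Sp_{2h}$, we can precompose $\psi$ with an automorphism of $S_h$ so that our Lagrangian lies in this set. The $(1,0)$-parts of the free family then span a space $\Omega$ of dimension $h$.

By Corollary 4.2, $K$ maps onto a finite index subgroup of $\pi_1C(\Omega)$. This subgroup is a surface group of genus at least $h$, so $K$ maps onto $S_h$. The induced map $\hat K\to\hat S_h$ is a surjection between isomorphic finitely generated profinite groups, and hence an isomorphism. Since $K$ is residually finite, $K\cong S_h$.

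Finally, $\Pi$ acts on $H_1(S_h,\mathbb Z_p)$ with infinite image. Otherwise the period map of the Kodaira fibration would be constant, and Torelli's theorem would make it isotrivial. So $\Gamma$ acts on $H_1(K,\mathbb Z_p)$ with infinite image. By Corollary C, $\Gamma$ is a Kodaira fibration group with base genus $g$ and fibre genus $h$. ∎
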